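\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\d}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}

\title{Minimal energy levels with exactly two ergodic measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $n\ge3$ we construct a $C^\infty$ sphere in $\R^{2n}$ whose
characteristic flow is minimal and has exactly two ergodic invariant
probability measures, one of which is the Liouville measure. This shows that
the lower bound of Ginzburg and Niche for the number of ergodic measures on an
energy level is sharp in dimension six and higher. Together with the theorem
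of Fish and Hofer, it also answers Herman's question on minimal energy levels
in every dimension. The construction uses a symplectic plug whose core can be
dragged across the manifold by arbitrarily small perturbations.
\end{abstract}

\begin{theorem}\label{thmain}
For every $n\ge3$, there is a $C^\infty$ embedded $(2n-1)$-sphere in standard
symplectic $\R^{2n}$ whose characteristic flow is minimal and has exactly two
ergodic invariant probability measures. One of them is the Liouville measure.
\end{theorem}

Neither the number of measures nor the dimension can be lowered. Ginzburg and
Niche \cite{GN} proved that for $n\ge2$ the Hamiltonian flow on a compact
regular energy level in $\R^{2n}$ is never uniquely ergodic. Fish and Hofer
\cite{FH} proved that for $n=2$ it is never minimal, that is, some orbit fails
to be dense. They thereby settled the first case of Herman's question
\cite{HermanICM} whether a smooth compact hypersurface in $\R^{2n}$, $n\ge2$,
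can have a minimal characteristic flow. By Theorem~\ref{thmain}, the answer is
yes in $\R^6$ and in every higher dimension. In $\R^4$, Prasad \cite{Prasad}
asks whether there are always at least three ergodic measures. We do not
answer that question, but its analogue is false for every $n\ge3$.

The closest earlier examples are of two kinds. Katok \cite{Katok} perturbed
ellipsoids to make the Liouville measure ergodic. His hypersurfaces retain $n$
closed orbits, so they have at least $n+1$ ergodic measures and are not
minimal. Ginzburg \cite{Ginzburg}, Herman \cite{Herman}, and Kerman
\cite{Kerman} removed the closed orbits of an ellipsoid for $n\ge3$ with
symplectic versions of Wilson's plug \cite{Wilson}, and Ginzburg and G\"urel
\cite{GG} did so for $n=2$ in class $C^2$. Each of these plugs contains a
compact invariant set, its core, so these flows are not minimal either.

We combine the two constructions. Section~\ref{splugs} defines a set $\cA$ of
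2-forms on the sphere, the \emph{plugged ellipsoids}. Theorem~\ref{thmain}
comes from the following result.

\begin{theorem}\label{thgeneric}
For a residual set of Hamiltonian structures in the $C^\infty$ closure of
$\cA$, the characteristic flow is minimal, the Liouville measure is ergodic,
and there is at most one other ergodic measure.
\end{theorem}

The framework is the conjugation method of Anosov and Katok \cite{AK}, in the
Baire category form of Fathi and Herman \cite{FaH}. That method controls the
orbits outside the core. To move the core itself we use an effect like one in
G.~Kuperberg's volume-preserving twisted plug \cite{Kuperberg}. There the flow
stalls on a whole annulus of closed leaves, and nearby leaves advance so
slowly that a flat change in the vector field gives them a full extra turn.
Our plug stalls on an open set. When it is opened by an amount $\eps$, a
further change of size $O(\eps)$ has an effect of size one on the holonomy. We
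use this effect to pull a part of the core along any suitable family of orbit
segments. The plug is shaped so that such families reach every open set.

\section{Preliminaries}\label{sprelim}

Throughout, $n\ge3$. Objects are $C^\infty$ unless stated otherwise, and their
convergence is $C^\infty$ convergence on compact sets. Measures converge
weakly.

Call a function $k\ge0$ \emph{tame} if, locally, each of its derivatives is
$O(k^{1-\eta})$ for every $\eta>0$. Positive functions are tame, and so is
$e^{-1/z}$ extended by zero to $z\le0$. Sums and products of tame functions
are tame. A derivative of order $l$ of $1/(k+\delta)$ is a sum of products of
$i\le l$ derivatives of $k$, divided by $(k+\delta)^{i+1}$. For tame $k$ it is
therefore $O(\delta^{-1-l\eta})$, so that
\begin{equation}\label{etame}
\frac{\delta^2}{k+\delta}\longrightarrow0\qquad\text{as }\delta\to0^+.
\end{equation}

\subsection{Hamiltonian structures}

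A \emph{Hamiltonian structure} is a closed 2-form with 1-dimensional kernel.
The integral curves of the kernel are its \emph{characteristics}. Let $\cH$ be
the space of Hamiltonian structures on $S=S^{2n-1}$. It is open in a Fr\'echet
space, so its closed subsets are Baire spaces.

Fix a volume form $\vol$ on $S$ of total volume 1. Each $\omega\in\cH$ has a
characteristic field $X$, defined by $\iota_X\vol=\omega^{n-1}$, which
preserves $\vol$. If $\omega$ is induced by an embedding in $\R^{2n}$, the
Hamiltonian flow on the image is a time change of the flow of $X$. The time
change gives a bijection of ergodic measures and takes $\vol$ to the Liouville
measure.

\begin{lemma}\label{lopen}
The structures induced by embeddings $S\to\R^{2n}$ form an open subset of
$\cH$.
\end{lemma}
\begin{proof}
Let $i$ induce $\omega$ from the standard form $\omega_{\rm st}$. Since
$H^2(S)=0$, a nearby structure is $\omega+i^*d\beta$ for a small 1-form
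$\beta$ on $\R^{2n}$ supported in a fixed compact set. Moser's argument gives
a diffeomorphism $\psi$ with $\psi^*\omega_{\rm st}=\omega_{\rm st}+d\beta$.
The required embedding is $\psi\circ i$.
\end{proof}

\subsection{Ellipsoids}

Write the actions $\pi|z_i|^2$ on $\C^n$ as $(I,J)\in\R^{n-1}\times\R$, and
the angles, of period 1, as $(\phi,t)$. For $a$ near $(1,\dots,1)$, consider
the ellipsoid $J=1-a\cdot I$. Identify these ellipsoids with $S$ by
$T^n$-equivariant diffeomorphisms that depend smoothly on $a$ and preserve
$(t,\phi,I)$ where $\sum I_i<1/2$. All coordinate computations take place in
this region, with all $I_i>0$. The resulting structure $\omega_a$ is given
there by
$$\omega_a=dI\wedge(d\phi-a\,dt).$$

Call $a$ \emph{generic} if the entries of $(a,1)$ are rationally independent.
Then every invariant measure of the ellipsoid flow is $T^n$-invariant. Call
$a$ \emph{prime} if $(a,1)$ is proportional to a vector of distinct primes.
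Both kinds are dense, the second by the prime number theorem. For prime $a$,
the characteristics are the orbits of a circle action which is free off the
$n$ coordinate circles. The quotient $B$ is a symplectic manifold off $n$
points. A Hamiltonian isotopy supported away from these points lifts to
automorphisms of $\omega_a$ that commute with the circle action and are
supported over the same set.

Write $I=(I_0,q)$ with $q\in\R^{n-2}$, and put $\alpha=q_1$. Split
$\phi=(\phi_0,\phi')$ and $a=(a_0,a')$ in the same way. We will use affine
functions and the corresponding vector fields
$$\mu=I_0-b_0-b\cdot q,\qquad \xi=\d_{\phi_0}-b\cdot\d_{\phi'}.$$
With the locally defined coordinates $\theta=\phi_0-a_0t$ and
$p=\phi'-a't+b\theta$, we have
\begin{equation}\label{esplit}
\omega_a=d\mu\wedge d\theta+dq\wedge dp,\qquad \xi=\d_\theta.
\end{equation}
If $b$ is rational, $\xi$ generates a free circle action. The quotient $V$ of
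a level of $\mu$ then has local coordinates $(t,q,p)$ and the Hamiltonian
structure $dq\wedge dp$. It does not depend on the level.

\subsection{Equidistribution}

The next lemma is a version of Katok's permutation argument \cite{Katok}. Its
use to control all invariant measures at once is due to Fayad and Katok
\cite{FK} and, in the symplectic setting, to Le Roux and Seyfaddini
\cite{LRS}.

\begin{lemma}\label{lequi}
Let $W$ be a symplectic manifold with a Hamiltonian flow that has no fixed
points. Every compact connected $K\subset W$ has arbitrarily small open
neighborhoods $O$ with the following property. For every continuous
$\Phi:W\to\R^l$ and $\eta>0$, there is a Hamiltonian diffeomorphism $\kappa$,
compactly supported in $O$, such that every invariant probability measure $m$
satisfies
$$\Big|\int_O\Phi\circ\kappa\,dm-m(O)\,\Phi_O\Big|<\eta.$$
Here $\Phi_O$ is the mean of $\Phi$ over $O$ with respect to symplectic
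volume.
\end{lemma}
\begin{proof}
Use Darboux charts in which the flow has constant velocity $(1,\dots,1)$. Let
$O$ be a connected finite union of small round balls in such charts. Their
boundary spheres cut $O$ into pieces, each contained in one chart. An orbit
meets the spheres at only countably many times, so they are null for every
invariant measure. By weak compactness, a thin neighborhood of them has
uniformly small measure.

Tile the pieces by a fine cubical grid, discard the incomplete cubes, and
shrink the others slightly. The flow is transverse to all faces. We thus obtain
disjoint closed cubes $E_1,\dots,E_N$ of equal size, on each of which $\Phi$
is nearly constant, whose complement in $O$ has small volume and uniformly
small measure for all $m$.

Subdivide each $E_i$ into much smaller cubes, with a multiple of $N$ to a
side, and again shrink them slightly. Color their layers in the first
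coordinate direction cyclically with $N$ colors. Transversality shows that
every $m$ gives each color approximately the mass $m(O)/N$. It suffices to
move the small cubes of color $i$ into $E_i$.

In fact every permutation of the small cubes can be realized. Two adjacent
cubes are exchanged by a Hamiltonian in one pair of conjugate variables, cut
off in the other variables within the gaps. To pass from $E_i$ to $E_j$, fix
in advance a Hamiltonian isotopy in the connected set
$O\setminus\bigcup E_k$ that carries a small ball beside $E_i$ to one beside
$E_j$, by a translation in the two charts. If the subdivision is fine enough,
cubes on the boundary can be slid out into these balls, exchanged, and slid
back.
\end{proof}

\section{Plugs}\label{splugs}

In a mirror-image plug, orbits stall first on one set and then on its mirror
image, and the two effects cancel. Ours has the same cancellation, but the
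places where orbits stall split and merge as $\alpha$ varies. Part of the plug
occupies the entire $t$-circle, so it is not contained in a flow box.

\subsection{The pattern}

Fix small numbers $0<\alpha_0<\alpha_1$. An \emph{arc} in the cylinder with
coordinates $(t,\alpha)$ will mean a parametrized segment
$[t_0,t_1]\times\{\alpha\}$, which may wind many times around the circle.

\begin{lemma}\label{lpattern}
There are functions $h:S^1\times\R\to[0,1]$ and $g:S^1\times\R\to\R$ with the
following properties.
\begin{itemize}
\item[(i)] Wherever $h<1$, $g=\pm1$. Each $t$-circle contains zeros of $h$
with both signs of $g$, and $\int g\,\psi(h)\,dt=0$ over it for every
continuous $\psi$.
\item[(ii)] Outside a compact subinterval of $(\alpha_0,\alpha_1)$, $h$ and
$g$ do not depend on $\alpha$, and $g=0$ for $1/4\le|t|\le1/2$.
\item[(iii)] The set $\{h<1\}$ has three components: $W_0$, where $g=1$, and
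$W_1,W_2$, where $g=-1$. Each meets $\{h<r\}$ in a connected set, for every
$0<r<1$.
\item[(iv)] For each $i$ there is a path of arcs whose endpoints are zeros of
$h$ in $W_i$. The function $h$ vanishes near the first arc. Along the path,
$\alpha$ starts above $\alpha_0$, increases at first, and never returns to its
initial value. For each $r$, once an arc meets $\{h<r\}$ at a point with the
sign opposite to that of $W_i$, so do all later arcs.

For $i=1,2$, the last arc contains a zero of $h$ in $W_0$, and no arc comes
near $W_{3-i}$. For $i=0$, the last arc lies at $\alpha=\alpha_1$, and its
length can be any prescribed positive integer.
\end{itemize}
\end{lemma}
\begin{proof}
Regard $\alpha$ as time. A \emph{well} is an interval, labelled with a sign,
on which $h$ falls monotonically from 1 and then rises monotonically back to
1. Between wells, $h=1$. A standard well is a translate of one fixed narrow
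profile that vanishes on an interval. We use three moves and their reverses.
Wells may \emph{slide}. In a \emph{birth}, a positive and a negative well with
equal profiles deepen monotonically from nothing until they are standard. In
a \emph{split}, a positive and a negative standard well each widen their flat
bottoms and grow a bump in the middle, in the same way, until each has become
two standard wells.

Under these moves $h$ always has the same distribution on the positive wells
as on the negative ones. Put $g=\pm1$ on the wells and extend it so that
$\int g\,dt=0$, using a partition of unity in $\alpha$. This gives (i).

Record the cyclic order of the wells as a word. Let $E_+$ be the sequence
$$(+\,-)\to(+\,+\,-\,-)\to(+\,+\,-\,+\,-\,-)\to(+\,-\,+\,-).$$
It consists of a split, a birth between the two positive wells, and the
merger of the first two and of the last two wells. Its positive wells sweep
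out one connected set. Its negative wells sweep out two, an old one and a new
one. Define $E_-$ by exchanging signs. The reverse of $E_+$ can be applied to
$(+\,-\,+\,-)$ so as to remove either negative well. The two positive wells
then merge across the place where it was.

A \emph{fork} is $E_-$ followed by the reverse of $E_+$. In a fork, the wells
of each sign sweep out a connected set. A \emph{turn} is $E_+$ followed by the
reverse of $E_+$ that removes the old negative well. In a turn, the positive
wells sweep out a connected set, and the negative wells sweep out one
component attached to each end. Starting from $(+\,-)$, perform a fork, a turn,
and a fork, pausing before each and finally sliding the wells back to their
initial positions. This gives (ii) and (iii).

For $i=1,2$, start with a short arc at the bottom of the negative well before
the corresponding fork. Let its ends follow the two halves of that well
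through $E_-$. For $i=0$, do the same with the positive well, through the
entire turn. The two halves meet again after one has gone around the circle
relative to the other, so the arc can be given length 1. Now move both ends
back through the turn along a single path of zeros of $h$, keeping the length
fixed, and repeat. Each repetition adds 1 to the length. Finally move both ends
along a single path to $\alpha_1$. In all cases the arc meets no well of the
opposite sign until one is born inside it. Once that well is standard, the arc
always contains a zero of $h$ of the opposite sign.
\end{proof}

\subsection{Plugged ellipsoids}

Let $C$ be a segment in $q$-space parallel to the $\alpha$-axis, running from
some value below $\alpha_0$ to $\alpha_1$. For small $r$, let $Q_r$ be its
closed $r$-neighborhood in the maximum norm, and put
$$R_r=\{(u,h,q): |u|\le r,\ 0\le h\le r,\ q\in Q_r\}.$$
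Let $\beta_r(u,h,q)\in[0,1]$ be a product of one-variable bump functions which
is 1 exactly on $R_r$, is positive exactly on the relative interior of
$R_{2r}$, and is non-increasing in $|u|$. Building the factors from
$e^{-1/z}$, we may assume that $\beta_r$ and $k_r=1-\beta_r$ are tame.

A \emph{throttle} of size $r$ is a function $M(u,h,q)$ such that:
\begin{itemize}
\item $M(0,h,q)=0$, and $M\to\pm\infty$ as $u\to\pm\infty$;
\item $\d_uM\ge0$, with equality exactly on $R_r$;
\item $M$ does not depend on $q$ for $q\in Q_r$.
\end{itemize}
It is \emph{standard} if it is a constant multiple of $uk_r$ near $R_r$.

In $I$-space, let $D=\{\mu=0,\ q\in Q_r\}$, and let
$N=\{|\mu|\le\rho,\ q\in Q_{r+\rho}\}$ be a tube around it. Let
$\chi=\chi_1(\mu)\chi_2(q)$ be 1 near $D$ and 0 near $\d N$. Put
$$\cD=\{(t,\phi,I): I\in N,\text{ and }|t|\le1/3\text{ if }\alpha<\alpha_0\}.$$
Give $\cD\times\R$ the symplectic form $\omega_a+ds\wedge dt$. The \emph{plug}
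is the hypersurface
\begin{equation}\label{eplug}
\mu=M(u,h(t,\alpha),q),\qquad s=\chi(I)\,g(t,\alpha)\,u,
\end{equation}
parametrized by $(t,u,q,\phi)$. It is smooth and embedded, because
$\chi g=\pm1$ near every point where $\d_uM=0$. It agrees with $\{s=0\}$ near
$\d\cD$.

An \emph{insertion map} is an embedding $j$ of a neighborhood of $\cD$ into
$S$ which preserves $\omega_a$ and is the identity near
$\{\alpha\ge\alpha_0\}$, and such that each coordinate circle contains the
image of a point with $\mu=0$, $q\in C$, and $\alpha<\alpha_0$. Replacing
$j(\cD)$ by the plug gives a closed manifold $\Sigma$ with a Hamiltonian
structure. It is a sphere, since perturbing $M$ to $M+\delta u$ makes the plug
a graph. A \emph{marking} is any diffeomorphism $\Sigma\to S$. The set
$\cA\subset\cH$ consists of the structures obtained from all these choices and
all markings. We use the marking to regard $\vol$, open subsets of $S$, and
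functions on $S$ as living on $\Sigma$.

The actions $I$ are constant along characteristics in the plug. For $I\notin D$,
the plug is a graph $s=s(t,I)$, and $\int s\,dt=0$ by
Lemma~\ref{lpattern}(i). The map
\begin{equation}\label{epsi}
\Psi(t,\phi,I)=\Big(t,\ \phi+\d_I\int_{-1/2}^t s\,dt,\ I\Big)
\end{equation}
pulls $\omega_a$ back to $\omega_a+ds\wedge dt$ and is the identity near
$\d\cD$. It therefore extends to an isomorphism from
$\Sigma\setminus\{I\in D\}$ to $(S\setminus j\{I\in D\},\omega_a)$.

The \emph{core} is the set where $(u,h,q)\in R_r$. There the plug is tangent
to $\{\mu=0\}$, so the characteristics are the orbits of $\xi$. The core
consists of three \emph{sheets} $\Pi_0,\Pi_1,\Pi_2$, lying over
$W_0,W_1,W_2$. Each has connected interior and is a union of $\phi$-tori. On
any other characteristic with $I\in D$, $t$ is monotone and cannot cross
$\{h\le r\}$. Such a characteristic converges to the core in at least one time
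direction, and hence is not recurrent in that direction.

\begin{lemma}\label{lembed}
Some element of $\cA$ is induced by an embedding in $\R^{2n}$.
\end{lemma}
\begin{proof}
Take $a=(1,\dots,1)$, so that the characteristics are the Hopf circles. Choose
$n$ of them with $\mu=0$, $q\in C$, and $\alpha<\alpha_0$. The complement in
$\C P^{n-1}$ of the tori $\{I\in N,\alpha\ge\alpha_0\}$ is connected, so a
Hamiltonian isotopy supported in it moves these circles to the coordinate
circles. Its lift restricts to an insertion map. The resulting $\Sigma$ is
isomorphic to the sphere with the plug inserted by the identity. For small $r$
and $\rho$, the equation $J=1-a\cdot I+s$ embeds the latter in $\C^n$.
\end{proof}

\subsection{Adjusting a plug}\label{sadjust}

Nearby data give nearby hypersurfaces \eqref{eplug}. Identifying them by
diffeomorphisms near the identity, we get nearby elements of $\cA$. To
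\emph{arrange} a property will mean to obtain it by an arbitrarily small
change within $\cA$. The following operations are available.

\emph{Narrowing.} We may replace $N$ by a thinner tube around $D$, and $\chi$
accordingly, without changing the structure. The isomorphism is the
difference of the two shifts \eqref{epsi}. It preserves $t$ and $I$, and it is
the identity near $\{I\in D\}$ and outside the plug.

\emph{Shrinking.} Given $r'<r$, we may replace $M$ by $M+\delta uk_{r'}$ for
small $\delta>0$. This is a standard throttle of size $r'$. We may shorten the
left end of $C$ at the same time, provided that the condition on coordinate
circles survives.

\emph{Changing $a$ and $\mu$ slightly.} Here $j$ must be corrected. If
$\tilde a$ is near $a$, then $j^*\omega_{\tilde a}-\omega_{\tilde a}$ has a
small primitive that vanishes where $j$ is the identity. Correct $j$ on the
transversal $t=0$ by Moser's argument and extend along characteristics. Then a
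small Hamiltonian isotopy of the transversal, supported near $n$ points with
$\alpha<\alpha_0$, restores the condition on coordinate circles. The Moser
correction respects the symmetry $\xi$ wherever $j$ does.

\emph{Conjugating.} If $\kappa$ is an automorphism of $\omega_a$, then
$\kappa\circ j$ and $j$ give isomorphic structures. Also, the marking may be
composed with any automorphism of $\Sigma$.

Now fix a smooth $f:S\to\R^l$ and put $F=(1,f)$. On the core, $\xi=\pm wX$ for
a positive function $w$. For a finite $\xi$-invariant measure $m$ on the core,
define its \emph{weight}
$$c(m)=\int wF\,dm\in\R^{1+l}.$$
The measure $wm$ is $X$-invariant, and $c(m)$ is a positive multiple of
$(1,v)$, where $v$ is the mean of $f$ for that measure. The \emph{weights of a
sheet} are those of its $\xi$-invariant probability measures. For a closed
orbit $\gamma$ in the core, $c(\gamma)$ is the weight of its uniform
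probability measure.

A change \emph{does not disturb} a sheet if, under the markings, the new sheet
and its field $\xi$ are arbitrarily close to part of the old sheet and its
field. By compactness, such a change preserves the property that every orbit
in the sheet meets a given open set. It also preserves the property that all
weights of the sheet lie in a given open set. Narrowing, shrinking, and small
changes of $a$ and $\mu$ do not disturb any sheet.

\section{Dragging a characteristic}\label{sdrag}

Let $Y$ be an even-dimensional manifold and $y:Y\to\R$ a submersion. Let
$\Omega$ be a closed 2-form which is a Hamiltonian structure on each level of
$y$. Along a characteristic $\sigma(\tau)$ of a level, define $\Delta$ by
$$\iota_{\sigma'}\Omega=-\Delta\,dy.$$
We call $\int\Delta\,d\tau$ the \emph{phase} of $\sigma$. The function $\Delta$
is non-zero exactly on the open set $P$ where $\Omega$ is non-degenerate. On
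$Y\times S^1$, with a circle of any length, $\eps\,dy\wedge d\theta+\Omega$ is a
Hamiltonian structure. Its characteristics lie over those of the levels, with
$\theta'=-\Delta/\eps$. In the application, $P\times S^1$ will be the slightly
opened core.

A \emph{strip} is an embedding $\sigma:[0,1]\times[0,3]\to\{y=0\}$ such that
each $\sigma_\rho=\sigma(\rho,\cdot)$ is a characteristic. Near a strip, the
sign of $\Delta$ divides $P$ into $P_+$ and $P_-$. The strip is
\emph{admissible} if it lies in $P_+$ for $\tau\in[0,1]\cup[2,3]$, and if the
set of $\rho$ for which $\sigma_\rho$ meets $P_-$ is an interval containing 1.

\begin{lemma}\label{ldrag}
Let $\sigma$ be an admissible strip for $\Omega$, let $z\in\sigma_1((1,2))$,
and let $L>0$. Let $\Omega_\eps\to\Omega$ be closed forms, where $\eps\to0$.
For small $\eps$ there are diffeomorphisms
$$\Theta_\eps(v,\theta)=\big(\kappa_\eps(v),\ \theta+\Gamma_\eps(v)/\eps\big),$$
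supported over any given neighborhood of the strip, such that $\kappa_\eps$
converges to a diffeomorphism $\kappa$ and:
\begin{itemize}
\item[(i)] $\Theta_\eps^*(\eps\,dy\wedge d\theta+\Omega_\eps)
=\eps\,d(y\circ\kappa_\eps)\wedge d\theta+\Omega_\eps$, and
$y\circ\kappa_\eps=y$ outside a fixed compact subset of $P$.
\item[(ii)] The characteristic $\kappa^{-1}\sigma_0$ of the pair
$(y\circ\kappa,\Omega)$ passes through $z$ and has the same phase as
$\sigma_0$. Its function $\Delta$ is positive in $P_+$ and negative in $P_-$,
and its phase in $P_-$ is less than $-L$.
\end{itemize}
\end{lemma}
\begin{proof}
Apply the parametric Darboux theorem along the arc $\sigma(\cdot,1)$, and
extend the coordinates along characteristics. This gives coordinates
$(x,y,\tau)$ near the strip, with $\sigma(\rho,\tau)=((\rho,0,\dots,0),0,\tau)$,
in which $\Omega$ restricts on each level to
$\omega_0=dx_1\wedge dx_2+\cdots$. Since $\Omega$ is closed,
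$$\Omega=\omega_0+dy\wedge dG,\qquad\Delta=\d_\tau G$$
for some function $G$. There are such coordinates and functions for
$\Omega_\eps$, converging to those for $\Omega$. We will modify $\Omega$ twice.
The same formulas are to be applied to $\Omega_\eps$ in its own coordinates.
All conditions to be checked are open, so they hold for small $\eps$.

Define $X_K$ by $\iota_{X_K}\omega_0=d_xK$. Let
$\varphi(x,y,\tau)=(\varphi_{y,\tau}(x),y,\tau)$ be a compactly supported
family of Hamiltonian diffeomorphisms. Then
$$\varphi^*\omega_0=\omega_0-dK'\wedge dy-dK\wedge d\tau,$$
where $K'$ and $K$ are the compactly supported Hamiltonians of
$(D\varphi_{y,\tau})^{-1}\d_y\varphi_{y,\tau}$ and
$(D\varphi_{y,\tau})^{-1}\d_\tau\varphi_{y,\tau}$. Let $G'$ agree with $G$
outside a compact set, and put $\Gamma=G'-G\circ\varphi-K'$. The map
$(\varphi,\theta+\Gamma/\eps)$ pulls $\eps\,dy\wedge d\theta+\Omega$ back to
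$\eps\,dy\wedge d\theta+\Omega'$, where
$$\Omega'=\omega_0+dy\wedge dG'-dK\wedge d\tau.$$
The characteristic field on the levels and the function $\Delta$ become
\begin{equation}\label{edelta}
X'=\d_\tau-X_K,\qquad\Delta'=X'G'-\d_yK.
\end{equation}
Call this modification \emph{allowed} if it is joined to the trivial one by a
path along which $K$ and $G'-G$ are supported in a compact subset of
$P\setminus\{z\}$, and $\Delta'$ does not vanish on $P$.

For small $\delta>0$, let $\nu:\R\to\R$ be supported in $[-\delta,\delta]$,
with
$$\nu(0)=0,\qquad\nu'(0)=1,\qquad-\delta\le\nu'\le1,\qquad|\nu|\le\delta^2.$$

\emph{First modification.} We change nothing on the level $y=0$, and no total
phase, but we achieve
\begin{equation}\label{eslack}
\int_1^2\Delta(\rho',\tau)\,d\tau<\int_0^3\Delta(\rho,\tau)\,d\tau
\quad(\rho\le\rho'),\qquad \int_1^2\Delta(1,\tau)\,d\tau<-L.
\end{equation}
Fix $\rho'$. We seek a function $e(\tau)$ of integral zero, compactly
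supported where $0<\tau<3$, $\tau\ne\tau(z)$, and $\Delta(\rho',\tau)\ne0$,
such that $\Delta-e$ has the sign of $\Delta$ and satisfies \eqref{eslack} at
$\rho'$. If $\sigma_{\rho'}$ meets $P_-$, take $e$ large and positive on an
interval in $P_-$, and negative in $(2,3)$. If it does not, then neither does
any earlier segment, so the right side of the first inequality has a positive
lower bound. In this case let $e$ remove almost all of $\Delta$ from $(1,2)$,
again compensating in $(2,3)$.

The same $e$ works for nearby $x$, and the conditions are convex. A partition
of unity gives a compactly supported $A(x,\tau)$, with $\d_\tau A$ supported
in $P\setminus\{z\}$, such that $\Delta-\d_\tau A$ has all these properties on
$y=0$. Let $\varphi_{y,\tau}$ be the time-$\lambda\nu(y)$ map of
$A(\cdot,\tau)$, for $0\le\lambda\le1$, and let $G'=G$. Then $K$ is the
integral of $\d_\tau A$ along this flow, so
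$$\Delta'=\Delta-\lambda\nu'(y)\,\d_\tau A+O(\delta).$$
The support of $K$ is within $O(\delta)$ of that of $\d_\tau A$ on $y=0$. For
small $\delta$ the modification is therefore allowed, and at $\lambda=1$ it
gives \eqref{eslack}.

\emph{Second modification.} Choose new coordinates as above for the modified
form. Changing $x$ by the time-$y$ map of a Hamiltonian adds that Hamiltonian
to $G$ on $y=0$, so we may assume that $G(x,0,1)=0$. Writing $G(\rho,\tau)$ for
the values on the strip, we have
\begin{equation}\label{eends}
G(\rho,0)<G(\rho',1),\qquad G(\rho',2)<G(\rho,3)\qquad(\rho\le\rho').
\end{equation}
Take a new, smaller $\delta$. Let $H(x)$ be $\nu(x_2)$ times a cutoff function
of the other variables, equal to 1 near the unit segment of the $x_1$-axis and
supported within $\delta$ of it. The time-1 map of $H$ takes $0$ to
$(1,0,\dots,0)$. Along every orbit of $H$, $\dot x_1\ge-\delta$.

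Let $\zeta(y)\in[0,1]$ be supported in $[-\delta,\delta]$, with $\zeta(0)=1$
and $|\zeta'|\le2/\delta$. Let $\vartheta(\tau)\in[0,1]$ be supported in
$(0,3)$ and equal to 1 near $[1,2]$. Let $\varphi_{y,\tau}$ be the
time-$\lambda\zeta\vartheta$ map of $-H$. Then $K=-\lambda\zeta\vartheta'H$ is
supported in the two end zones $0<\tau<1$ and $2<\tau<3$, within $P_+$.

A characteristic of $X'$ moves from $x$ to some $x'$ in the first zone and
back to $x$ in the second. With $G'=G$, its phases in the two zones are
$$G(x',y,1)-G(x,y,0)+\lambda\zeta'H,\qquad
G(x,y,3)-G(x',y,2)-\lambda\zeta'H.$$
Since $x_1'\ge x_1-\delta$ and $|\zeta'H|\le2\delta$, both are positive for
small $\delta$, by \eqref{eends}. Hence on each such segment we can replace
$\Delta'$ by a positive function with the same integral and the same values
near the ends. A partition of unity in $(x,y,\lambda)$ does this smoothly,
with no change at $\lambda=0$ or away from the support of $K$. Define $G'-G$
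by integrating the difference along $X'$. By \eqref{edelta}, the resulting
modification is allowed.

At $\lambda=1$, the characteristic that enters at $\sigma_0(0)$ follows
$\sigma_1$ for $1\le\tau\le2$ and leaves at $\sigma_0(3)$. Its total phase is
unchanged, and its phase in $P_-$ is less than $-L$ by \eqref{eslack}.

The two modifications join $\Omega_\eps$ to a form $\Omega'_\eps$ by a path
whose derivative has primitives supported in a compact subset of
$P\setminus\{z\}$. The forms in the path are symplectic on that subset.
Moser's argument gives convergent diffeomorphisms $\psi_\eps$, supported there,
with $\psi_\eps^*\Omega'_\eps=\Omega_\eps$. Composing the two modifications
with $\psi_\eps\times\mathrm{id}$ gives $\Theta_\eps$.
\end{proof}

\section{Moving the core}\label{score}

Fix a non-empty open set $U\subset S$. This section proves two lemmas. The
first changes one orbit of a sheet, and the second makes the whole sheet
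resemble that orbit.

\begin{lemma}\label{lcapture}
In each of the following cases we can arrange, without disturbing the other
sheets, that $b$ is rational and that the interior of $\Pi_i$ contains a closed
orbit $\gamma$ which meets $U$ and has the stated weight.
\begin{itemize}
\item[(a)] If $i=0$, then $|c(\gamma)|$ can be made larger than any given
number.
\item[(b)] Let $i=1$ or $2$. Suppose that every orbit in $\Pi_0$ meets $U$,
that the weights of $\Pi_0$ are at distance less than 1 from a vector $c_0$,
and that the weights of $\Pi_i$ have norm less than $A$. Then
$|c(\gamma)-Lc_0|<(2A+2)L$ for some $L\ge1$.
\end{itemize}
\end{lemma}

\begin{lemma}\label{lconc}
Suppose that $b$ is rational and that $\gamma$ is a closed orbit in the
interior of $\Pi_i$ which meets $U$. We can arrange, without disturbing the
other sheets, that every orbit in $\Pi_i$ meets $U$ and every weight of $\Pi_i$
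is at distance less than 1 from $c(\gamma)$.
\end{lemma}
\begin{proof}
The quotient $W$ of the interior of $\Pi_i$ by the circle action is a
connected symplectic manifold. On it, $\alpha$ generates a flow without fixed
points. The weights of the circles define a continuous function on $W$, and the
circles that meet $U$ form a neighborhood of $[\gamma]$.

The part of $W$ with $u=h=0$ and $q\in C$ is compact and has volume zero. Let
$K$ be a compact connected set containing it, consisting of a small ball about
$[\gamma]$ and a set of volume zero. If $O$ in Lemma~\ref{lequi} is close to
$K$, almost all of its volume is in the ball. Thus there is a $\kappa$ which
carries almost all of the Haar measure of each torus with $u=h=0$, $q\in C$
close to $[\gamma]$.

Lift $\kappa$ horizontally to an automorphism of $\Sigma$ supported in the
interior of $\Pi_i$, and compose the marking with it. Each of these tori now
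meets $U$, and its Haar measure has weight close to $c(\gamma)$. By continuity
the same holds for the tori in $R_{r'}$ for some $r'>0$. Shrink to size $r'$,
and perturb $b$ so that $\xi$ is minimal and uniquely ergodic on every torus.
\end{proof}

\subsection{Reaching an open set}\label{sreach}

We begin the proof of Lemma~\ref{lcapture}. In case (b), the only preparation
is to make $b$ rational, $a$ generic, and $M$ standard. In case (a) we also
need an invariant torus of the ellipsoid that meets both $U$ and the inserted
plug. We obtain it in three steps, with $a$ prime and $b$ rational.

\emph{Step 1.} Choose a point of $U$ which is outside the plug or has $u\ne0$.
In the second case, shrinking gives it $\mu\ne0$, and narrowing then puts it
outside the plug. So we may assume that $U$ contains an open set outside
$j(\cD)$. Call the present tube $N_1$. Extend $C$ slightly to the right, to a
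value $\alpha^*>\alpha_1$, so that at $\mu=0$ it remains in the interior of
$N_1$. Let $T^*\subset S$ be the $n$-torus over its new endpoint.

\emph{Step 2.} Each coordinate circle passes through $j(\cD)$ with some
constant value $p_k$ of $p$. Let $\Lambda$ be the union of the 2-dimensional
sets
$$\{t=0,\ \mu=0,\ p=p_k,\ q\in C,\ \alpha\le\alpha_0\}$$
and of the $n$-tori with $\mu=0$, $q\in C$, and $\alpha\ge\alpha_0$. The image
of $j(\Lambda)$ in $B$ has connected, dense complement. Indeed, a segment in
the interior of the moment simplex does not separate it, and the other pieces
have codimension at least 2. Hence there is an automorphism $\kappa$ of
$\omega_a$, supported away from the characteristics through $j(\Lambda)$, that
carries a point of $U\setminus j(\cD)$ to $T^*$.

We next withdraw the plug from the support of $\kappa$. This requires care when
$n=3$, since the image of $j\{I\in D\}$ may separate $B$. Let $C'\subset C$ be
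the subsegment that starts just to the left of $\alpha_0$. A Hamiltonian of
the form $(p-p_k)_1H(q,p)$ moves the line $p=p_k$, $q\in C$ along itself at any
prescribed speed. Using such Hamiltonians, choose an automorphism $\iota$ of
$\cD$ that stretches $C'$ over $C$ on each of these lines. It preserves $t$
and $\mu$, and it is supported close to the lines, where $\alpha<\alpha_0$ and
$q\in Q_r$.

In that region the equations \eqref{eplug} do not involve $q$ or $p$. Thus
$\iota$ preserves the plug, and $j\circ\iota$ defines the same $\Sigma$. For
this insertion map the coordinate circles pass over $C'$. Shrink to $C'$ and a
small size $r$, and narrow. The inserted plug is now close to the
characteristics through $j(\Lambda)$, so $\kappa$ is an automorphism of
$\Sigma$. After changing the marking by it, $U$ meets $T^*$ outside the plug.

\emph{Step 3.} Let $t_*$ be the center of the positive well at $\alpha_1$. The
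ellipsoid flow and $\xi$ generate a 2-torus in $T^n$. Choose $\phi_*$ so that
the orbit of $(t_*,\phi_*)$ under this 2-torus misses a chosen point of
$U\cap T^*$.

Near these angles, take an invariant Hamiltonian $(p-p_*)_1H$, where $p_*$ is
the value of $p$ on that orbit. Let it be supported over the part of $N_1$ where
$\alpha>\alpha_1+r/2$. Choose $H$ so that its flow stretches the interval
$[\alpha_1,\alpha_1+3r/4]$ over $[\alpha_1,\alpha^*]$, along the extension of
$C$ at $\mu=0$ and at the angles $(t_*,\phi_*)$. Compose $j$ with this
automorphism. It preserves $\mu$ and $\xi$ and does not move
$j\{\alpha\le\alpha_0\}$.

We temporarily allow this $j$, although it is not the identity for
$\alpha>\alpha_1+r/2$. There we restrict $\cD$ to $|t|\le1/3$, as at the left
end. Now perturb $a$ to be generic, correcting $j$ at both ends as in
Section~\ref{sadjust}. The following open conditions persist.
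\begin{itemize}
\item The $n$-tori near the extended segment at $\mu=0$, from the start of the
path in Lemma~\ref{lpattern}(iv) to $\alpha^*$, miss $j\{\alpha\le\alpha_0\}$.
So they meet the plug only where $j$ preserves $\mu$ and $\xi$.
\item The set $U$ meets $T^*$ outside the plug.
\item Over $[\alpha_1,\alpha^*]$, the points with angles $(t_*,\phi_*)$ lie in
$j\{h<r,\ g=1,\ q\in\operatorname{int}Q_r\}$.
\end{itemize}

\subsection{Opening the core}\label{sopen}

We now treat both cases together. Let $\alpha^0$ be the initial value of
$\alpha$ on the path of arcs for $W_i$. Put $\ell=-\eta(\alpha-\alpha^0)$,
where $\eta>0$ is rational and so small that $|\ell|<r/4$ on $N$. Let
$\beta(h,q)=\beta_{r/2}(0,h,q)$. For small rational $\delta>0$, put
$\eps=\delta^2$ and replace $\mu$ and $M$ by
$$\mu_\eps=\mu-\eps\ell,\qquad
M_\eps=M+\frac{\eps\,u\,k_{r/4}}{(1-\delta)\beta+\delta}.$$
Then $M_\eps$ is a throttle of size $r/4$, and $M_\eps\to M$ by \eqref{etame}.
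The resulting manifolds $\Sigma_\eps$ converge to $\Sigma$. They belong to
$\cA$, because after narrowing the plug does not reach the region altered in
Step 3.

Where $j$ preserves $\xi$, the old circle action is still a symmetry of
$\Sigma_\eps$. Pass to the quotient and put $y=\mu/\eps$. By \eqref{esplit},
the structure is locally $\eps\,dy\wedge d\theta+\Omega_\eps$. We describe two
overlapping regions of the quotient in which $\Omega_\eps$ converges.

The first is given by $|u|<r$, $h<r/2$, $q\in\operatorname{int}Q_{r/2}$, and
$\alpha>\alpha_0$. Here $\beta=1$ and $M=0$. In the coordinates $(t,u,q,p)$,
\begin{equation}\label{efirst}
y=\ell+uk_{r/4},\qquad\Omega_\eps=dq\wedge dp+g\,du\wedge dt,
\end{equation}
independently of $\eps$.

The second lies over the tori near $C$, or its extension, with
$\alpha>\alpha^0$, and has $|y|$ small compared with $\alpha-\alpha^0$. We use
coordinates $(v,y)\in V\times\R$. Inside the plug $0<|y-\ell|<r/2$, so the plug
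is a graph. We claim that the solution $u$ of $M_\eps=\eps(y-\ell)$ converges
smoothly to a function $u_0$. Where $\beta>0$, the equation is
$$uk_{r/4}=(y-\ell)\big((1-\delta)\beta+\delta\big),$$
whose solution is non-degenerate since $y\ne\ell$. Near the boundary of
$\{\beta>0\}$ we have $k_{r/4}=1$. There, for $|u|\le r$, the standard throttle
is $M=uk(h,q)$, with $k$ tame and $k\beta=0$. Hence
$$u=(y-\ell)\Big((1-\delta)\beta+\frac{\delta^2}{k+\delta}\Big)
\longrightarrow(y-\ell)\beta$$
by \eqref{etame}. Elsewhere $\d_uM>0$, and $u\to0$ by the implicit function
theorem. This proves the claim. Moreover $\d_yu_0>0$ where $\beta>0$, and
$u_0=0$ where $\beta=0$.

The maps of $V$ induced by $j$ at the levels $\mu=\eps y$ converge to the map
$j_0$ induced at $\mu=0$. Thus in the second region
$$\Omega_\eps\longrightarrow\Omega=dq\wedge dp+(j_0)_*\,d(gu_0\,dt).$$
The transition between the two regions does not depend on $\eps$, so they form
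a fixed manifold $Y$ as in Section~\ref{sdrag}. The set $P$ consists of the
points of the plug with $\beta>0$. On characteristics oriented by $t$, the sign
of $\Delta$ is that of $g$. On compact subsets of $P\times S^1$, our
coordinates on $\Sigma_\eps$ converge to coordinates on the interior of the
core of $\Sigma$.

In the second region, the level $y=0$ is isomorphic to $V$ with the form
$dq\wedge dp$. The isomorphism is a shift of $p$ inside the plug, as in
\eqref{epsi}, and it preserves the plug coordinates $t$ and $q$.

\subsection{The strip}

Under this isomorphism, an arc of Lemma~\ref{lpattern}(iv), together with a
value of $p$, determines a characteristic segment in $\{y=0\}$ with $q\in C$.
We use these segments once $\alpha$ is slightly larger than $\alpha^0$.

To begin the family, use \eqref{efirst}. Keep $t$ at the bottom of the well,
and follow the curve $\eta(\alpha-\alpha^0)=uk_{r/4}$ from $u=0$ to just beyond
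$u=r/4$. Both $u$ and $q$ are constant on the short characteristic segments
through this curve, so these segments form an embedded strip. It can be joined
to the preceding family. Its first segment $\sigma_0$ lies in the interior of
the new sheet $\Pi_i$. It is part of a closed characteristic in $Y$, because
the flow of $\ell$ is periodic.

In case (b), we stop at the last arc. It contains a point $z$ which, in the
limit, represents a circle in the old sheet $\Pi_0$. Every torus in that sheet
meets $U$. So after translating the family in $p$, the circle over $z$ meets
$U$.

In case (a), choose a large integer $k$ such that $k(a,1)$ is very close to $0$
in $T^n$. Use the path of arcs with final length $k$, choosing $p$ so that the
last segment starts at $(t_*,\phi_*)$. Then continue from $\alpha_1$ to
$\alpha^*$ with the angles and the length fixed. By Section~\ref{sreach}, both
ends remain in the part of $P$ where $g=1$. Each of these last segments also
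meets the part where $g=-1$. Indeed, a $t$-line in the plug passes through
both wells, and for one of the two ends the negative well lies on the inner
side. For $k$ large, the segment over $\alpha^*$ is so dense in $T^*/S^1$ that
it contains an interior point $z$, outside the plug, whose circle meets $U$.

The path of arcs may pass the same value of $\alpha$ several times. To separate
these segments, let $p_1$ increase strictly along the family, by a very small
total amount. Since $a$ is generic, the characteristics of $V$ are not closed.
The segments have bounded length, so the family becomes an embedded strip.
Orient it so that $\Delta>0$ at the ends, and take the end zones short. It is
admissible by Lemma~\ref{lpattern}(iv). Over a contractible neighborhood of
the strip, $\theta$ is a well-defined circle coordinate.

\begin{proof}[Proof of Lemma~\ref{lcapture}]
Apply Lemma~\ref{ldrag} to this strip, and pull back the structure of
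$\Sigma_\eps$ by $\Theta_\eps$. The result is in $\cA$. It differs from the
structure of $\Sigma_\eps$ by $\eps\,d(y\circ\kappa_\eps-y)\wedge d\theta$,
which is supported in a fixed compact subset of $P\times S^1$. So it too
converges to the structure of $\Sigma$. The strip meets the new core only in
$\Pi_i$, so the other sheets are not disturbed.

Let $T>0$ be the phase of the closed characteristic containing $\sigma_0$. Its
preimage under $\kappa_\eps$ passes arbitrarily close to $z$. Hence there is an
orbit $\gamma_\eps$ over this preimage which meets $U$. It lies in the interior
of the pulled-back sheet $\Pi_i$, and it is closed because $\mu_\eps$ has
rational slope.

It remains to compute its weight. This is the integral of $F$ over
$\gamma_\eps$ with respect to the time of $X$, divided by the period of the new
field $\xi$. On $\Sigma_\eps$ that field has $\theta'=1$, so each circuit in
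$Y$ contributes $T/\eps$ to the period. After pulling back, the tangent to
$\gamma_\eps$, parametrized by $\tau$, is $-(\Delta+o(1))\xi/\eps$ in terms of
the old field $\xi$. Here $\Delta$ refers to the limiting closed curve, which
contains $\kappa^{-1}\sigma_0$. Where $\Delta\ne0$ the rapid rotation averages
over the old circles, and the rest contributes $o(1/\eps)$ per circuit. Thus
$$c(\gamma_\eps)\longrightarrow\frac1T\oint|\Delta|\,c(\gamma_\tau)\,d\tau,$$
where $\gamma_\tau$ is the circle of the old core over the point with parameter
$\tau$.

By Lemma~\ref{ldrag}(ii), the measure $|\Delta|\,d\tau/T$ has mass $L$ in $P_-$
and mass $L+1$ in $P_+$, for a number $L$ which can be made as large as we
like. Since $w$ has a positive minimum on the old core, this proves (a). In
case (b), $P_-$ lies in $\Pi_0$ and $P_+$ lies in $\Pi_i$. So the limit differs
from $Lc_0$ by at most $L+A(L+1)\le(2A+1)L$ when $L\ge1$.
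\end{proof}

\section{Two ergodic measures}\label{stwo}

For a non-empty open $U\subset S$, a smooth $f:S\to\R^l$, and $\eta>0$, let
$\mathcal G(U,f,\eta)\subset\cH$ be the set of structures with two properties.
First, every characteristic meets $U$. Second, there is a point $v$ in the
convex hull of $f(S)$ such that, for every invariant probability measure $m$,
$\int f\,dm$ is at distance less than $3\eta$ from the segment joining
$\int f\,\vol$ to $v$. This set is open, since $S$ is compact and limits of
invariant measures are invariant.

\begin{lemma}\label{ldense}
Every element of $\cA$ is a limit of elements of
$\cA\cap\mathcal G(U,f,\eta)$.
\end{lemma}
\begin{proof}
We may assume that $\eta<1/4$. By adding a component, we may also assume that
$f_1$ is supported in $U$ and that $\int f_1\,\vol=1$.

\emph{The core.} Let $A$ exceed the norms of all weights of the given sheets.
Apply Lemmas~\ref{lcapture}(a) and~\ref{lconc} to $\Pi_0$. Then its orbits meet
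$U$, and its weights are within 1 of a vector $c_0$ which is as large as we
wish compared with $A$. Write $c_0$ as a multiple of $(1,v)$. Next apply
Lemmas~\ref{lcapture}(b) and~\ref{lconc} to $\Pi_1$, and then to $\Pi_2$. Each
weight of each sheet is now a positive multiple of a vector within $2A+3$ of
$c_0$. So if $c_0$ is large enough, every $X$-invariant probability measure $m$
on the core satisfies
\begin{equation}\label{ecore}
m(U)>0,\qquad\Big|\int f\,dm-v\Big|<\eta.
\end{equation}
Shrink until the core has very small volume, and make $a$ prime. This
preserves \eqref{ecore}.

\emph{The closed characteristics.} Let $Z\subset B$ be the image of
$j\{I\in D\}$. It is closed, has volume zero, and contains the $n$ singular
points. By \eqref{epsi}, the points $o\in B\setminus Z$ correspond to closed
characteristics of $\Sigma$. Every other characteristic lies in the core or
converges to it in one direction. So every invariant measure is carried by the
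core and by these closed characteristics.

Let $\Phi(o)$ be the integral of $F$ over the characteristic $o$, with respect
to the time of $X$. The integral of $\Phi$ over $B\setminus Z$ is proportional
to that of $F\,\vol$ over the complement of the core. As $o$ approaches $Z$,
the probability measures on these characteristics accumulate only on measures
carried by the core. Therefore there is a continuous $\zeta:B\to[0,1]$,
vanishing near $Z$, such that:
\begin{itemize}
\item each closed characteristic with $\zeta(o)<1$ satisfies \eqref{ecore};
\item $\int_B\zeta\Phi$ is a positive multiple of $(1,v')$, where
$|v'-\int f\,\vol|<\eta$.
\end{itemize}

\emph{The last perturbation.} Let $W$ be $B$ with the singular points and the
tori $\{I\in D,\alpha\ge\alpha_0\}$ removed. It is connected and invariant
under the torus action, and a generic one-parameter subgroup has no fixed
points in it. Apply Lemma~\ref{lequi} to $\zeta\Phi$, with $K$ containing the
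support of $\zeta$ and with a small accuracy $\eta'$. Lift the resulting
$\kappa$ to $S$. After narrowing, $\kappa^{-1}\circ j$ is an insertion map for
the same structure. In this presentation, replace $a$ by generic vectors
$a^{(k)}\to a$. We claim that the resulting structures lie in
$\mathcal G(U,f,\eta)$ for large $k$.

Let $m_k$ be any invariant probability measures for them. Pass to a subsequence
so that $m_k\to m$. By \eqref{epsi} and a time change, the part of $m_k$ off
the core corresponds to a finite invariant measure of the ellipsoid flow. This
measure is $T^n$-invariant because $a^{(k)}$ is generic. For large $k$ its mass
is bounded by a constant $A'$ independent of $\kappa$, since $\Psi$ preserves
$t$, $dt(X)$ is bounded in the plug, and $\kappa$ commutes with the circle
action.

A further subsequence of these measures converges. The limit projects to a
torus-invariant measure $\bar m$ on $B$, of mass at most $A'$ once the period
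is normalized to 1. Off the core, $m$ is the integral of the closed
characteristics against the restriction of $\kappa_*\bar m$ to $B\setminus Z$.
Consequently
$$\int F\,dm=\int(\zeta\Phi)\circ\kappa\,d\bar m+\lambda\,(1,v''),
\qquad\lambda\ge0,\quad|v''-v|<\eta.$$
The last term collects the core and the closed characteristics weighted by
$1-\zeta$. The first term is within $A'\eta'$ of a non-negative multiple of
$(1,v')$. So for small $\eta'$, $\int f\,dm$ is within $2\eta$ of the required
segment.

If $\lambda>0$, then $m(U)>0$ by \eqref{ecore}. If $\lambda=0$, then
$\int f_1\,dm\ge1-2\eta$, and again $m(U)>0$. The sequence $m_k$ was arbitrary.
Thus for large $k$, every invariant probability measure gives $U$ positive mass
and has its mean of $f$ at distance less than $3\eta$ from the segment.
Finally, every characteristic meets $U$, since otherwise its closure would
carry an invariant measure that gives $U$ no mass.
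\end{proof}

\begin{proof}[Proof of Theorem~\ref{thgeneric}]
Let $U$ run through a countable basis. Let $f$ run through the initial segments
of a $C^0$-dense sequence of smooth functions, and let $\eta$ run through the
reciprocals of the positive integers. By Lemma~\ref{ldense}, the intersection
of the sets $\mathcal G(U,f,\eta)$ is residual in the closure of $\cA$ in
$\cH$.

For a structure in this intersection, every characteristic is dense. For each
$f$, the means of $f$ for all invariant probability measures lie on one segment
with endpoint $\int f\,\vol$. These functions separate signed measures. Hence
the convex set of invariant probability measures has dimension at most one, and
$\vol$ is one of its extreme points.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmain}]
By Lemmas~\ref{lopen} and~\ref{lembed}, the structures induced by embeddings
contain a non-empty open subset of the closure of $\cA$. Choose one that
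satisfies Theorem~\ref{thgeneric}. Its flow is minimal and has at most two
ergodic measures, including the Liouville measure. By the theorem of Ginzburg
and Niche stated in the introduction, it has at least two.
\end{proof}

\end{document}
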